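\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}

\title{Curvature of regular free boundaries in obstacle problems\\
for Pucci and Bellman operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that regular free boundaries in the obstacle problem for Pucci's
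operators are $C^{2,\alpha}$ in every dimension, together with a parabolic
counterpart. In the plane, with constant right-hand side, we find the optimal
regularity: they are $C^{2,1}$ and in general not $C^3$. For convex
semialgebraic Bellman operators $F$, we show that all regular free boundaries
are pointwise twice differentiable if and only if
$\xi\mapsto F(\xi\otimes\xi)$ is differentiable.
\end{abstract}

\section{Introduction}\label{S1}

We study the free boundary $\Gamma=\partial\{u>0\}\cap B_1$ in the obstacle
problem
\begin{equation}\label{e.obs}
F(D^2u)=f\chi_{\{u>0\}},\qquad u\geq0\qquad\mbox{in }B_1\subset\R^n,
\end{equation}
where $n\geq2$ and $f>0$. The operator $F$ is always a \emph{Bellman operator}:
\begin{equation}\label{e.bellman}
F(M)=\max_{A\in\A}\tr(AM)\qquad\mbox{or}\qquad F(M)=\min_{A\in\A}\tr(AM),
\end{equation}
where $\A$ is a compact set of symmetric matrices with eigenvalues in
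$[\lambda,\Lambda]$, $\lambda>0$. If $\A$ contains all such matrices, these
are Pucci's operators $\M^+$ and $\M^-$. A solution of \eqref{e.obs} is a
nonnegative $u\in C^1(B_1)$ that satisfies $F(D^2u)=f$ in $\{u>0\}$ in the
viscosity sense. A point $x_0\in\Gamma$ is \emph{regular} if
$r_j^{-2}u(x_0+r_jx)\to\frac12(\xi\cdot x)_+^2$ in $C^1_{loc}$ for some
$r_j\to0$ and $\xi\neq0$.

For the Laplacian, Caffarelli \cite{C77} proved that $\Gamma$ is $C^1$ near
regular points, and Kinderlehrer and Nirenberg \cite{KN} showed that it is then
smooth when the data are. For convex operators, the $C^{1,\alpha}$ regularity is
due to Lee \cite{Lee}. This first order theory was extended by Lee and
Shahgholian \cite{LS}, Figalli and Shahgholian \cite{FS}, Indrei and Minne
\cite{IM}, and Ros-Oton and Torres-Latorre \cite{RT}.

The known results beyond $C^{1,\alpha}$ require a differentiable operator.
Besides \cite{KN}, we mention Audrito and Kukuljan \cite{AK} and Lian and Zhang
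\cite{LZ22} for parabolic equations. Recently, Zahl \cite{Z} proved that flat
free boundaries are smooth for smooth operators without convexity. He points
out that Pucci's operators have no linearization at the one-dimensional
solution, and proposes the study of operators of this kind. Indeed, $D^2u$ has
rank one on $\Gamma$, while for $\lambda<\Lambda$ the operators $\M^\pm$ are
not differentiable at any singular matrix. To our knowledge, it was not known
whether their regular free boundaries are $C^2$, nor whether they can fail to
be $C^\infty$. We answer both questions.

The curvature of $\Gamma$ is a third derivative of $u$, so it lies one order
beyond the Evans--Krylov theorem. We gain this order as follows. The deviation
$w$ from the one-dimensional solution vanishes on a flat boundary and solves,
up to higher order terms, an equation that is still nonlinear. However, the
nonlinearity involves only tangential derivatives. Consequently $w/y_n$,
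regarded as a radial function in three normal variables, solves a convex or
concave equation with no boundary, and the Evans--Krylov theorem applies to
this quotient. The higher order terms are handled by Caffarelli's perturbation
method \cite{CC}, in the form developed by Lian and Zhang \cite{LZ20,LZ22} for
solutions whose lower order derivatives vanish at a boundary point.

We need two definitions. H\"older spaces and degrees of polynomials are
parabolic (see Notation \ref{notation}).

\begin{definition}\label{d.point}
A function $\varphi$ is \emph{$C^{k,\alpha}$ at a point} $z_0$ if there is a
polynomial $P$ of degree at most $k$ such that
$|\varphi(z)-P(z)|\leq C|z-z_0|^{k+\alpha}$ in some $Q_r(z_0)$. We use the same
term for the graph of $\varphi$.
\end{definition}

For a unit vector $\nu$, set
\[
h(\xi)=F(\xi\otimes\xi),\qquad \A_\nu=\{A\in\A: A\nu\cdot\nu=h(\nu)\},
\]
and let $F_\nu$ be the operator \eqref{e.bellman} with $\A_\nu$ in place of
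$\A$. Then $F_\nu$ is the one-sided directional derivative of $F$ at
$\nu\otimes\nu$. In particular,
\begin{equation}\label{e.conormal}
h\mbox{ is differentiable at }\nu\iff
A\nu\mbox{ is the same for all }A\in\A_\nu.
\end{equation}

\begin{definition}\label{d.adm}
Let $K>0$ and $0<\beta<1$. A unit vector $\nu$ is
\emph{$(K,\beta)$-admissible} if $h$ is differentiable at $\nu$ and
\begin{equation}\label{e.rate}
|F(\nu\otimes\nu+M)-h(\nu)-F_\nu(M)|\leq K\|M\|^{1+\beta}
\qquad\mbox{for }\|M\|\leq1.
\end{equation}
\end{definition}

\begin{remark}\label{r.pucci}
For $\M^\pm$, all directions are admissible with the same constants. Indeed,
$h$ is a multiple of $|\xi|^2$. Given $M$, let $m=(M_{1n},\dots,M_{n-1,n},0)$.
Conjugation by the rotation $\exp(m\otimes e_n-e_n\otimes m)$ makes
$e_n\otimes e_n+M$ block diagonal up to $O(\|M\|^2)$. Hence
\[
\M^+(e_n\otimes e_n+M)=\Lambda+\Lambda M_{nn}+\M^+(M')+O(\|M\|^2),
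\]
and similarly for $\M^-$.
\end{remark}

\begin{remark}\label{r.semi}
If $F$ is semialgebraic, for instance if $\A$ is finite, then \eqref{e.rate}
holds at each $\nu$ for some $K$ and $\beta$. The reason is that the supremum
of the left-hand side over $\|M\|\leq r$ is a semialgebraic function of $r$
which is $o(r)$. If $F$ is also rotation invariant, all directions are
admissible with the same constants.
\end{remark}

Our first main result is the following.

\begin{theorem}[$C^{2,\alpha}$ regularity]\label{t.pucci}
Let $F=\M^+$ or $F=\M^-$, let $f\in C^{1,\beta}(B_1)$ be positive, and let $u$
solve \eqref{e.obs}. Then $\Gamma$ is a $C^{2,\alpha}$ hypersurface near every
regular point, where $\alpha>0$ depends only on $n,\lambda,\Lambda$ and $\beta$.
\end{theorem}

\begin{remark}
The proof applies to every rotation invariant semialgebraic Bellman operator,
with $\alpha$ depending also on $F$.
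\end{remark}

In the plane we obtain the optimal regularity.

\begin{theorem}[Optimal regularity in the plane]\label{t.plane}
Let $n=2$, $f\equiv1$, and $F=\M^+$ or $F=\M^-$.
\begin{enumerate}
\item[(i)] For every solution of \eqref{e.obs}, the regular part of $\Gamma$ is
locally a $C^{2,1}$ curve, and it is real analytic outside a discrete subset.
\item[(ii)] If $\lambda<\Lambda$, there is a solution for which $0$ is a regular
point and $\Gamma$ is not $C^3$ in any neighborhood of $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Adding variables shows that $C^3$ regularity fails in every dimension. We do
not determine the best exponent in Theorem \ref{t.pucci} for $n\geq3$.
\end{remark}

Theorem \ref{t.pucci} follows from a pointwise result. It covers parabolic
equations and needs no sign condition on $u$.

\begin{theorem}[Pointwise $C^{2,\alpha}$ regularity]\label{t.main}
Let $\varphi=\varphi(x',t)$ and $f=f(x,t)>0$ be of class $C^{1,\beta}$, with
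$\varphi(0)=|D\varphi(0)|=0$. Set $\Omega=Q_1\cap\{x_n>\varphi\}$ and
$\Gamma=Q_1\cap\{x_n=\varphi\}$. Let $u$ be a viscosity solution of
\begin{equation}\label{e.par}
\left\{\begin{aligned}
&F(D^2u)-u_t=f&&\mbox{in }\Omega;\\
&u=|Du|=0&&\mbox{on }\Gamma,
\end{aligned}\right.
\end{equation}
with $u$ and $Du$ continuous in $\Omega\cup\Gamma$. There is $\alpha>0$,
depending only on $n,\lambda,\Lambda$ and $\beta$, with the following
properties.
\begin{enumerate}
\item[(i)] If $e_n$ is $(K,\beta)$-admissible, then $\varphi$ is $C^{2,\alpha}$
at $0$.
\item[(ii)] If all unit vectors near $e_n$ are $(K,\beta)$-admissible, then
$\varphi\in C^{2,\alpha}$ near $0$. In particular, the curvature and the normal
velocity of $\Gamma$ are H\"older continuous there.
\end{enumerate}
\end{theorem}

The differentiability of $h$ cannot be dropped.

\begin{theorem}[Unbounded curvature]\label{t.corner}
Let $F$ be a convex Bellman operator, and suppose that $h$ is not
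differentiable at the unit vector $\nu$. Then \eqref{e.obs} with $f\equiv1$ has
a solution for which $0$ is a regular point with normal $\nu$ and
\[
\limsup_{\Gamma\ni x\to0}\frac{|x\cdot\nu|}{|x|^2}=\infty.
\]
\end{theorem}

An example is $F(D^2u)=\Delta u+|u_{12}|$ with $\nu=e_2$. Thus the
$C^{1,\alpha}$ regularity for general convex operators cannot be improved to
$C^{1,1}$. The last two theorems give a characterization.

\begin{corollary}\label{c.iff}
For a convex semialgebraic Bellman operator and $f\equiv1$, the following are
equivalent.
\begin{enumerate}
\item[(a)] The function $\xi\mapsto F(\xi\otimes\xi)$ is differentiable.
\item[(b)] For every solution of \eqref{e.obs} and every regular point $x_0$,
$\Gamma$ is $C^{2,\alpha}$ at $x_0$ for some $\alpha>0$.
\item[(c)] For every solution of \eqref{e.obs} and every regular point $x_0$,
$\Gamma$ is $C^{1,1}$ at $x_0$.
\end{enumerate}
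\end{corollary}

Section \ref{S2} contains the $C^{3,\alpha}$ estimate on a flat boundary. In
Section \ref{S3}, we apply it to prove Theorems \ref{t.main} and \ref{t.pucci}.
Theorem \ref{t.plane} is proved in Section \ref{S4}, and Theorem \ref{t.corner}
and Corollary \ref{c.iff} in Section \ref{S5}.

\begin{notation}\label{notation}\mbox{}
\begin{enumerate}
\item $x=(x',x_n)$ and $|(x,t)|=(|x|^2+|t|)^{1/2}$. The variable $t$ has degree
two.
\item $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0]$, $Q_r=Q_r(0)$,
$Q_r^+=Q_r\cap\{x_n>0\}$, $S_r=Q_r\cap\{x_n=0\}$ and $B_r^+=B_r\cap\{x_n>0\}$.
\item $D$ and $D^2$ are spatial derivatives, and $D'^2$ is the Hessian in the
first $n-1$ variables.
\item $\|M\|$ is the operator norm of a symmetric matrix, and $M'$ is its upper
left $(n-1)\times(n-1)$ block, extended by zeros when needed.
\item $\|P\|$ is the sum of the absolute values of the coefficients of a
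polynomial.
\item A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$.
\end{enumerate}
\end{notation}

\section{Boundary $C^{3,\alpha}$ regularity}\label{S2}

We first treat a model equation and then its perturbations. We use freely the
interior H\"older, Evans--Krylov and Schauder estimates and the stability of
viscosity solutions \cite{CC,W}.

Let $\G$ be the set of convex or concave functions $g$ on symmetric
$(n-1)\times(n-1)$ matrices such that $g(0)=0$ and
$\M^-(N)\leq g(B+N)-g(B)\leq\M^+(N)$. This set is compact under locally uniform
convergence. With $g$, it contains $N\mapsto(g(B+sN)-g(B))/s$ for all $B$ and
$s>0$. For $g\in\G$, define
\[
\Lo_gw=w_t-w_{nn}-y_n\,g\big(D'^2w/y_n\big).
\]
If $g$ is positively homogeneous of degree one, then
$\Lo_gw=w_t-w_{nn}-g(D'^2w)$. The general form arises when we subtract cubic
polynomials and rescale. Let $\Cu_g$ be the set of polynomials
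\begin{equation}\label{e.cubic}
P=y_n\Big(a+p\cdot y'+\tfrac12By'\cdot y'+\tfrac c6\,y_n^2+(c+g(B))\,t\Big).
\end{equation}
They all satisfy $\Lo_gP=0$.

\subsection{Boundary $C^{3,\alpha}$ regularity for the model problem}

\begin{lemma}\label{l.model}
There are universal constants $0<\bar\alpha<1$ and $C_1$ with the following
property. Let $g\in\G$, and let $w\in C(Q_1^+\cup S_1)$ be a viscosity solution
of $\Lo_gw=0$ in $Q_1^+$ with $|w|\leq1$ and $w=0$ on $S_1$. Then there is
$P\in\Cu_g$ such that $\|P\|\leq C_1$ and
\[
|w-P|\leq C_1y_n|(y,t)|^{2+\bar\alpha}\qquad\mbox{in }Q_{1/2}^+.
\]
\end{lemma}

\begin{proof}
The operator $M_{nn}+y_ng(M'/y_n)$ is uniformly elliptic with universal
constants, is convex or concave in $M$, and vanishes at $M=0$. Moreover,
\[
|y_ng(M'/y_n)-\bar y_ng(M'/\bar y_n)|\leq C\|M\|\,|y_n-\bar y_n|/y_n.
\]
Hence $w$ is a classical solution in $Q_1^+$. By Krylov's boundary estimate
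(\cite{Kr}; see also \cite[Section 2.1]{LZ22}), $w/y_n$ extends continuously to
$S_{1/2}$ and is bounded in $Q_{1/2}^+$ by a universal constant.

For $z\in\R^3$, let $\Psi(y',z,t)=w(y',|z|,t)/|z|$. This function is continuous
and bounded in the cylinder of radius $1/2$ in $\R^{n+2}\times\R$. The classical
formula for radial functions in $\R^3$ gives $\Delta_z\Psi=w_{nn}/|z|$. Thus
\begin{equation}\label{e.lift}
\Psi_t=\Delta_z\Psi+g(D^2_{y'}\Psi)\qquad\mbox{for }z\neq0.
\end{equation}

The equation also holds across $\{z=0\}$ in the viscosity sense. Indeed, let
$\psi$ be smooth, and let $\Psi-\psi$ have a strict local maximum at a point
with $z=0$. Then $\Psi-\psi-\varepsilon/|z|$ has local maxima at points with
$z\neq0$ that converge to this point as $\varepsilon\to0$. Since $1/|z|$ is
harmonic and independent of $(y',t)$, we have
$\psi_t\leq\Delta_z\psi+g(D^2_{y'}\psi)$ at these points, and hence in the
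limit. Minima are treated in the same way.

By the Evans--Krylov theorem, $\Psi$ satisfies a universal interior
$C^{2,\bar\alpha}$ estimate. Its second order Taylor polynomial at $0$ is
invariant under orthogonal transformations of $z$ and solves \eqref{e.lift}.
Therefore it equals the bracket in \eqref{e.cubic} with $y_n=|z|$. Multiplying
by $y_n$ gives the conclusion.
\end{proof}

\subsection{Boundary pointwise $C^{3,\alpha}$ regularity for perturbed equations}

In this subsection, $w$ is always continuous in $Q_1^+\cup S_1$ and vanishes on
$S_1$, and $D^2w$ and $w_t$ are continuous in $Q_1^+$.

\begin{lemma}\label{l.approx}
There is a universal $C_2$ such that for every $\varepsilon>0$ there is
$\delta=\delta(n,\lambda,\Lambda,\varepsilon)>0$ with the following property.
If $g\in\G$, $|w|\leq1$ and $|\Lo_gw|\leq\delta(1+\|D^2w\|)$ in $Q_1^+$, then
\begin{equation}\label{e.lip}
|w|\leq C_2y_n\qquad\mbox{in }Q_{1/2}^+,
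\end{equation}
and there is $P\in\Cu_g$ such that $\|P\|\leq C_2$ and
\begin{equation}\label{e.approx}
|w-P|\leq C_2|(y,t)|^{3+\bar\alpha}+\varepsilon\qquad\mbox{in }Q_{1/4}^+.
\end{equation}
\end{lemma}

\begin{proof}
For small $\delta$, the operators $M_{nn}+y_ng(M'/y_n)\pm\delta\|M\|$ are
uniformly elliptic with universal constants. Thus $w$ satisfies the two Pucci
inequalities with right-hand side bounded by $1$. The boundary Lipschitz
estimate gives \eqref{e.lip}, and $w$ satisfies interior H\"older estimates.

Suppose that \eqref{e.approx} fails for sequences $w_j,g_j$ with
$\delta_j\to0$. Along a subsequence, $g_j\to g\in\G$ and $w_j\to w$ uniformly
in $Q_{1/2}^+$. The limit vanishes continuously on $S_{1/2}$ and solves
$\Lo_gw=0$ in the viscosity sense. Lemma \ref{l.model}, rescaled to
$Q_{1/2}^+$, gives $P\in\Cu_g$ with $\|P\|\leq C$ and
$|w-P|\leq C|(y,t)|^{3+\bar\alpha}$ in $Q_{1/4}^+$, where $C$ is universal.
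Replacing $g(B)$ by $g_j(B)$ in \eqref{e.cubic}, we obtain $P_j\in\Cu_{g_j}$
with $P_j\to P$. If $C_2\geq C+1$, then $P_j$ has the required properties for
large $j$, a contradiction.
\end{proof}

If $w$ vanishes to second order at the origin, the polynomial can be taken
homogeneous. As in \cite{LZ20,LZ22}, this follows from a uniform pointwise
estimate of lower order.

\begin{lemma}\label{l.key}
Let $0<\alpha<\bar\alpha$ and $0<\beta<1$. There are $\delta,\eta\in(0,1/4)$,
depending only on $n,\lambda,\Lambda,\alpha$ and $\beta$, with the following
property. Suppose that $g\in\G$, $|w|\leq1$, $w=o(|(y,t)|^2)$ at $0$, and
\[
|\Lo_gw|\leq\delta|(y,t)|^\beta(1+\|D^2w\|)\qquad\mbox{in }Q_1^+.
\]
Then \eqref{e.lip} holds, and there is $H\in\Cu_g$, homogeneous of degree
three, such that $\|H\|\leq C_2$ and $|w-H|\leq\eta^{3+\alpha}$ in $Q_\eta^+$.
\end{lemma}

\begin{proof}
Write the polynomial in Lemma \ref{l.approx} as $P=R+H$, where
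$R=y_n(a+p\cdot y')$ and $H\in\Cu_g$ is homogeneous of degree three. Adding a
polynomial of the form $R$ to $w$ does not change $\Lo_gw$.

We first show that
\begin{equation}\label{e.second}
|w|\leq C|(y,t)|^{2+\beta}\qquad\mbox{in }Q_1^+,
\end{equation}
where $C$ depends only on $n,\lambda,\Lambda,\beta$. Estimate \eqref{e.approx}
implies $|w-R|\leq C\rho^3+\varepsilon$ in $Q_\rho^+$ for $\rho\leq1/4$. Fix
$\rho$ and $\varepsilon$ so that this is at most $\rho^{2+\beta}$, and let
$\delta_0$ be the corresponding constant of Lemma \ref{l.approx}. We construct
$R_m=y_n(a_m+p_m\cdot y')$, with $R_0=0$, such that
\[
|w-R_m|\leq\rho^{m(2+\beta)}\ \mbox{ in }Q^+_{\rho^m},\qquad
\rho^{-m}|a_{m+1}-a_m|+|p_{m+1}-p_m|\leq C_2\rho^{m\beta}.
\]
Given $R_0,\dots,R_m$, we have $|p_m|\leq C_2/(1-\rho^\beta)$. Let $r=\rho^m$ and
\[
W(y,t)=r^{-2-\beta}(w-R_m)(ry,r^2t),\qquad
\tilde g(N)=r^{1-\beta}g(r^{\beta-1}N).
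\]
Then $|W|\leq1$ and
\[
|\Lo_{\tilde g}W|=r^{-\beta}|(\Lo_gw)(ry,r^2t)|
\leq2\delta(1+|p_m|+\|D^2W\|)\leq\delta_0(1+\|D^2W\|)
\]
if $\delta$ is small. Applying Lemma \ref{l.approx} to $W$ and scaling back
gives $R_{m+1}$. The limit $R_\infty$ satisfies
$|w-R_\infty|\leq C|(y,t)|^{2+\beta}$. Since $w=o(|(y,t)|^2)$, we have
$R_\infty=0$, which proves \eqref{e.second}.

Now apply Lemma \ref{l.approx} to $w$ with $\varepsilon=s^{2+\beta}$, where
$s<1/4$ is to be chosen. By \eqref{e.approx} and \eqref{e.second},
$|R|\leq Cs^{2+\beta}$ in $Q_s^+$, so $\|R\|\leq Cs^\beta$. Hence
\[
|w-H|\leq C\eta^{3+\bar\alpha}+Cs^\beta\qquad\mbox{in }Q_\eta^+.
\]
It remains to choose first $\eta$, then $s$, and finally $\delta$ small.
\end{proof}

Iterating this lemma gives the main estimate of the section.

\begin{theorem}[Boundary $C^{3,\alpha}$ regularity]\label{t.flat}
Let $g\in\G$ be positively homogeneous of degree one, $0<\alpha<\bar\alpha$ and
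$K\geq1$. Suppose that, in $Q_1^+$,
\[
|\Lo_gw|\leq K\big(\|D^2w\|+|(y,t)|\big)^{1+\alpha},\qquad
|w|\leq K|(y,t)|^{2+\alpha},\qquad \|D^2w\|\leq K|(y,t)|^\alpha.
\]
Then there is $H\in\Cu_g$, homogeneous of degree three, such that $\|H\|\leq C$
and
\[
|w-H|\leq Cy_n|(y,t)|^{2+\alpha}\qquad\mbox{in }Q^+_{1/C},
\]
where $C$ depends only on $n,\lambda,\Lambda,\alpha$ and $K$.
\end{theorem}

\begin{proof}
Let $\delta$ and $\eta$ be given by Lemma \ref{l.key} with $\beta=\alpha^2$.
Replace $w$ by $\rho^{-2}w(\rho y,\rho^2t)$ and set
$\varepsilon=4K\rho^\alpha$, where $\rho$ is small. Then, in $Q_1^+$,
\[
|w|\leq\varepsilon,\qquad\|D^2w\|\leq\varepsilon|(y,t)|^\alpha,\qquad
|\Lo_gw|\leq KE^{1+\alpha},\quad E:=\|D^2w\|+\varepsilon|(y,t)|.
\]
We construct homogeneous cubics $H_m\in\Cu_g$, with $H_0=0$, such that
\begin{equation}\label{e.iter}
|w-H_m|\leq\varepsilon\eta^{m(3+\alpha)}\ \mbox{ in }Q^+_{\eta^m},\qquad
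\|H_{m+1}-H_m\|\leq C_2\varepsilon\eta^{m\alpha}.
\end{equation}
Given $H_0,\dots,H_m$, we have $\|H_m\|\leq C\varepsilon$. Write
$D'^2H_m=y_nB_m$. Let $r=\eta^m$ and
\[
W(y,t)=\frac{(w-H_m)(ry,r^2t)}{\varepsilon r^{3+\alpha}},\qquad
\tilde g(N)=\frac{g(B_m+\varepsilon r^\alpha N)-g(B_m)}{\varepsilon r^\alpha}.
\]
Then $|W|\leq1$, $W=o(|(y,t)|^2)$ and $\tilde g\in\G$. Since $\Lo_gH_m=0$,
\[
\Lo_{\tilde g}W(y,t)=\frac{(\Lo_gw)(ry,r^2t)}{\varepsilon r^{1+\alpha}}.
\]
Put $d=|(y,t)|$. At the point $(ry,r^2t)$ we have
\[
E\leq C\varepsilon rd+\varepsilon r^{1+\alpha}\|D^2W(y,t)\|
\qquad\mbox{and}\qquad E\leq C\varepsilon d^\alpha.
\]
Considering which term in the first bound is larger, we obtain
\[
E^{1+\alpha}\leq C(\varepsilon rd)^{1+\alpha}
+C(\varepsilon d^\alpha)^\alpha\,\varepsilon r^{1+\alpha}\|D^2W\|.
\]
Therefore
\[
|\Lo_{\tilde g}W|\leq CK\varepsilon^\alpha d^{\alpha^2}(1+\|D^2W\|),
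\]
with $C$ independent of $m$ and $\varepsilon$. Fix $\rho$ so that
$CK\varepsilon^\alpha\leq\delta$. Lemma \ref{l.key} gives a homogeneous cubic
$\bar H\in\Cu_{\tilde g}$. By the definition of $\tilde g$, the polynomial
$H_{m+1}=H_m+\varepsilon r^\alpha\bar H$ belongs to $\Cu_g$. This completes the
induction in \eqref{e.iter}.

The $H_m$ converge to some $H\in\Cu_g$, and
$\|H-H_m\|\leq C\varepsilon\eta^{m\alpha}$. By \eqref{e.lip} applied to $W$,
\[
|w-H|\leq|w-H_m|+|H_m-H|\leq C\varepsilon\eta^{m(2+\alpha)}y_n
\qquad\mbox{in }Q^+_{\eta^m/2}
\]
for every $m$. Scaling back completes the proof.
\end{proof}

\section{$C^{2,\alpha}$ regularity of free boundaries}\label{S3}

\subsection{The overdetermined problem}

We start from the following result of Lian and Zhang
\cite[Theorems 1.8 and 1.16]{LZ22}; the elliptic case is in \cite{LZ20}. Let
$\alpha\leq\beta$ be smaller than a universal constant, and let $u$ be as in
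Theorem \ref{t.main}. Then for each $z=(x_z,t_z)\in\Gamma$ there is a
homogeneous quadratic polynomial $P_z$ in $x-x_z$, vanishing on the tangent
plane, such that
\begin{equation}\label{e.LZ}
F(D^2P_z)=f(z),\qquad |u-P_z|\leq C|(x,t)-z|^{2+\alpha}
\ \mbox{ in }\Omega\cap Q_{r_0}(z).
\end{equation}
The constants $C$ and $r_0$ are uniform for $z$ near $0$. No differentiability
of $F$ is needed for this result.

We fix such an $\alpha$. We also require that the interior $C^{2,\alpha}$
estimate holds for $F$, and that $\alpha<\bar\alpha(n,\lambda/2,2\Lambda)$.

\begin{lemma}\label{l.C2}
Let $\xi(z)$ be the positive multiple of the inner spatial normal at
$z\in\Gamma$ with $h(\xi(z))=f(z)$. For $(x,t)\in\Omega$ near $0$, let
$z=(x',\varphi(x',t),t)$ and $d=x_n-\varphi(x',t)$. Then
\begin{equation}\label{e.C2}
|u_n(x,t)-\xi_n(z)^2d|\leq Cd^{1+\alpha},\qquad
\|D^2u(x,t)-\xi(z)\otimes\xi(z)\|\leq Cd^\alpha.
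\end{equation}
\end{lemma}

\begin{proof}
Let $z,z'\in\Gamma$ have the same time coordinate, and let $r=|z-z'|$. At this
time, $\Omega$ contains a ball of radius $cr$ within distance $Cr$ of both
points. In this ball $|P_z-P_{z'}|\leq Cr^{2+\alpha}$. Since $DP_{z'}(z')=0$, it
follows that $|DP_z(z')|\leq Cr^{1+\alpha}$. Letting $z'\to z$, we see that
$D^2P_z$ annihilates all tangent vectors. As $F(D^2P_z)=f(z)>0$, we conclude
that $D^2P_z=\xi(z)\otimes\xi(z)$.

We have $Q_{cd}(x,t)\subset\Omega\cap Q_{2d}(z)$. In this cylinder,
$u-P_z=O(d^{2+\alpha})$ solves an equation with the convex or concave operator
$F(\cdot+D^2P_z)-f(z)$ and the right-hand side $f-f(z)$. The interior
$C^{2,\alpha}$ estimate gives \eqref{e.C2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Multiplying $u$ and $f$ by a positive constant, we assume that $\xi(0)=e_n$.
Note that $\xi$ is a $C^\alpha$ function of $(x',t)$.

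\emph{Step 1: the Legendre transform.} By Lemma \ref{l.C2}, $u_{nn}\geq1/2$
near $0$. As in \cite{KN}, let
\[
y=(x',u_n(x,t)),\qquad v(y,t)=x_ny_n-u(x,t).
\]
Then $v$ is defined and continuous in some $Q_r^+\cup S_r$ and vanishes on
$S_r$. In $Q_r^+$ we have $v_n=x_n$, $v_t=-u_t$, $v_i=-u_i$ for $i<n$, and
\begin{equation}\label{e.T}
D^2u=T(D^2v),\qquad T(N)=-N'+\frac{\omega\otimes\omega}{N_{nn}},\quad
\omega=(-N_{1n},\dots,-N_{n-1,n},1).
\end{equation}
The map $T$ is a diffeomorphism of $\{N_{nn}>0\}$ onto itself. The matrix
$N=T^{-1}(\xi\otimes\xi)$ has $N'=0$, $N_{in}=\varphi_i$ for $i<n$, and
$N_{nn}=\xi_n^{-2}$. Hence \eqref{e.C2} gives
\begin{equation}\label{e.v}
v_n=\varphi(y',t)+\xi_n(y',t)^{-2}y_n+O(y_n^{1+\alpha}),\qquad
D^2v=N(y',t)+O(y_n^\alpha).
\end{equation}

\emph{Step 2: expansion at a boundary point.} Fix $z\in\Gamma$ near $0$ whose
normal $\nu$ is $(K,\beta)$-admissible. All constants below are independent of
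$z$. Translate $(y',t)$ so that $z$ corresponds to the origin, and write
$\xi=\xi(z)$. Let $l(y')$ be the affine Taylor polynomial of $\varphi$ at this
point, and set
\[
w^0=y_n\,l(y')+\frac{y_n^2}{2\xi_n^2}-v.
\]
By \eqref{e.v},
\begin{equation}\label{e.w0}
w^0_n=O(|(y,t)|^{1+\alpha}),\qquad w^0=O(|(y,t)|^{2+\alpha}),\qquad
D^2w^0=O(|(y,t)|^\alpha),
\end{equation}
and $w^0/y_n\to l(y')-\varphi(y',t)$ as $y_n\to0$.

Let $J$ be the matrix with rows $e_1,\dots,e_{n-1},\xi_n\xi$. Differentiating
$T$, we find
\[
D^2u=\xi\otimes\xi+J^TD^2w^0J+O(\|D^2w^0\|^2).
\]
Also $u_t=w^0_t$. By the first estimate in \eqref{e.w0},
$f(y',v_n,t)=f(z)-\ell(y)+O(|(y,t)|^{1+\alpha})$ for a linear function $\ell$
with bounded coefficients. Therefore \eqref{e.par} and \eqref{e.rate} give
\begin{equation}\label{e.w0eq}
|w^0_t-F_\nu(J^TD^2w^0J)-\ell(y)|\leq C\big(\|D^2w^0\|+|(y,t)|\big)^{1+\alpha}.
\end{equation}

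\emph{Step 3: reduction to Theorem \ref{t.flat}.} For $A\in\A_\nu$, let
$\hat A=JAJ^T$. Its eigenvalues lie in $[\lambda/2,2\Lambda]$, because $J$ is
close to the identity. By \eqref{e.conormal}, the vector
$b=\hat Ae_n=\xi_nJA\xi$ does not depend on $A$. Put $e=b/\sqrt{b_n}$. The last
row and column of $\hat A-e\otimes e$ vanish. Its upper left block is a Schur
complement of $\hat A$, so it also has eigenvalues in $[\lambda/2,2\Lambda]$.
Thus
\[
F_\nu(J^TMJ)=Me\cdot e+g(M'),
\]
where $g$ is a Bellman operator in $n-1$ variables with constants $\lambda/2$
and $2\Lambda$.

Write $\ell((y',0)+y_ne)=\ell'\cdot y'+\ell_ny_n$ and define
\[
w(y,t)=w^0\big((y',0)+y_ne,t\big)
+y_n^2\big(\tfrac12\ell'\cdot y'+\tfrac16\ell_ny_n\big).
\]
The added cubic has zero tangential Hessian, and it cancels the term $\ell$ in
\eqref{e.w0eq}. By \eqref{e.w0} and \eqref{e.w0eq}, $w$ satisfies the
assumptions of Theorem \ref{t.flat} after a fixed rescaling. Divide the
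conclusion of that theorem by $y_n$ and let $y_n\to0$. We obtain a polynomial
$q$ of degree two with $\|q\|\leq C$ and
\[
\big|\sqrt{b_n}\,\big(l(y')-\varphi(y',t)\big)-q(y',t)\big|
\leq C|(y',t)|^{2+\alpha}\qquad\mbox{on }S_{1/C}.
\]
For $z=0$, this is (i). In case (ii), the estimate holds uniformly at all
points near $0$. The characterization of H\"older spaces by polynomial
approximation then gives $\varphi\in C^{2,\alpha}$.
\end{proof}

\subsection{Application to the obstacle problem}

The next lemma is proved by the known argument of directional monotonicity and
boundary Harnack inequality \cite{C77,Lee,FS,RT}. We recall the proof because
the corresponding statement in \cite{RT} assumes that $F$ is convex and $C^1$.

\begin{lemma}\label{l.C1}
Let $f\in C^1(B_1)$ be positive, and let $0$ be a regular point of a solution
$u$ of \eqref{e.obs}. Then, near $0$ and after a rotation, $\{u>0\}$ is the
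region above a $C^{1,\beta_0}$ graph, where $\beta_0>0$ is universal.
\end{lemma}

\begin{proof}
In $\{u>0\}$, the function $u$ is $C^2$. Choose a measurable $A(x)\in\A$ such
that $Lu:=\tr(A(x)D^2u)=f$. If $F$ is a maximum, then
$L(u(\cdot+se)-u)\leq f(\cdot+se)-f$ for small $s$ of either sign. If $F$ is a
minimum, the inequality is reversed. Dividing by $s$ and letting $s\to0^\pm$,
we get $Lu_e=f_e$ in $\{u>0\}$ in the $L^n$-viscosity sense \cite{CCKS}.

Fix a small $\delta>0$. After a rotation and a rescaling, we may assume that
\[
\|u-\kappa(x_n)_+^2/2\|_{C^1(B_2)}+\|Df\|_{L^\infty(B_2)}\leq\varepsilon,
\]
where $\kappa>0$ is fixed and $\varepsilon$ is as small as we wish. Let $|e|=1$
and $e\cdot e_n\geq\delta$. Then $q=u_e-\delta u$ vanishes on $\Gamma$, and it
satisfies $q\geq-2\varepsilon$ and $Lq\leq-\delta f(0)/2$ in $\{u>0\}\cap B_2$.
For $x_0\in\{u>0\}\cap B_1$, apply the minimum principle in
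$\{u>0\}\cap B_1(x_0)$ to
\[
q+\frac{\delta f(0)}{4n\Lambda}|x-x_0|^2.
\]
For small $\varepsilon$, it gives $q(x_0)\geq0$. Thus $u_e\geq\delta u$ in
$B_1$ for all such $e$. Hence $\{u>0\}\cap B_1$ lies above a Lipschitz graph
with constant at most $2\delta$, is bounded by it, and $u_n>0$ there.

We now use \cite[Theorem 1.2]{RT}. It concerns two normalized solutions of the
same linear uniformly elliptic equation, with small bounded right-hand sides,
that vanish on a Lipschitz graph with small constant. If the second solution is
positive, their quotient is H\"older continuous up to the graph. For small
$\delta$ and $\varepsilon$, this applies to fixed multiples of $u_i$ and $u_n$.
So the positive level sets of $u$ are uniformly $C^{1,\beta_0}$ graphs near
$0$, and so is their limit $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.pucci}]
By Lemma \ref{l.C1} and Remark \ref{r.pucci}, Theorem \ref{t.main}(ii) applies
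to $u$, regarded as a stationary solution, with exponent $\min(\beta,\beta_0)$.
\end{proof}

\section{Optimal regularity of free boundaries in the plane}\label{S4}

In this section, $n=2$, $F=\M^\pm$ and $f\equiv1$. We rewrite the equation in
coordinates that follow the eigendirections of $D^2u$. It becomes linear when
the Hessian is taken as the independent variable. The use of quasiregular maps
for planar nonlinear equations is classical \cite{Ni}. For an interior $C^{2,1}$
estimate for planar Bellman equations with two operators, see \cite{CDS}.

\subsection{A first order system}

Let $\mu_1>\mu_2$ be the eigenvalues of $D^2u$. Near a regular point,
$\mu_1>0$ and $\mu_2$ is small. After multiplying $u$ by $\Lambda$ for $\M^+$,
or by $\lambda$ for $\M^-$, the equation is
\begin{equation}\label{e.eig}
\mu_1+k\mu_2=1,\qquad k=1\ \mbox{ if }\mu_2\geq0,\qquad k=k_0\ \mbox{ if }\mu_2<0.
\end{equation}
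Here $k_0=\lambda/\Lambda$ for $\M^+$ and $k_0=\Lambda/\lambda$ for $\M^-$. We
parametrize the matrices satisfying \eqref{e.eig} by
\[
M(s,\theta)=\mu_1\,\nu\otimes\nu+\mu_2\,\tau\otimes\tau,\qquad
\mu_2=\frac{1-e^{-(1+k)s}}{1+k},\qquad\mu_1=1-k\mu_2,
\]
where $\nu=(\cos\theta,\sin\theta)$, $\tau=(-\sin\theta,\cos\theta)$, and $k$ is
determined by the sign of $s$. Then $d\mu_2=(\mu_1-\mu_2)\,ds$ and
$d\mu_1=-k\,d\mu_2$. Set
\[
\sigma=\sqrt k\,s,\qquad\Phi=\theta+i\sigma,\qquad
\gamma(\sigma)=\sqrt k\,e^{(k-1)s}.
\]
Thus $\gamma=1$ for $\sigma\geq0$. For $\sigma<0$, $\gamma$ is an exponential
function with $\gamma(0^-)=\sqrt{k_0}$.

For functions $s,\theta$ and $1$-forms $\omega_1,\omega_2$ on a planar domain,
put
\[
E_1=d\theta\wedge\omega_2-k\,ds\wedge\omega_1,\qquad
E_2=d\theta\wedge\omega_1+ds\wedge\omega_2.
\]
If $\nu\omega_1+\tau\omega_2=dx$ for a map $x$ into $\R^2$, then
$d\omega_1=d\theta\wedge\omega_2$ and $d\omega_2=-d\theta\wedge\omega_1$. Hence
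\begin{equation}\label{e.id1}
d(M\,dx)=(\mu_1-\mu_2)(\nu E_1+\tau E_2),\quad
d(e^{-ks}\omega_1)=e^{-ks}E_1,\quad d(e^{-s}\omega_2)=-e^{-s}E_2.
\end{equation}
On the other hand, suppose that
\begin{equation}\label{e.XY}
\omega_1=e^{ks}dX,\qquad\omega_2=e^sdY
\end{equation}
for some functions $X,Y$. Then
\begin{equation}\label{e.id2}
d(\nu\omega_1+\tau\omega_2)=-\nu E_1+\tau E_2,\qquad
E_1+i\sqrt k\,E_2=e^s\,d\Phi\wedge(dY+i\gamma\,dX).
\end{equation}
These identities hold in the sense of distributions if $s,\theta$ are bounded
$W^{1,2}_{loc}$ functions and $x$, respectively $X$ and $Y$, are Lipschitz.
The jump of $k$ causes no difficulty, since $ks$ is a Lipschitz function of $s$
and $ds=0$ a.e.\ on $\{s=0\}$. Under \eqref{e.XY}, the equations $E_1=E_2=0$
are equivalent to
\begin{equation}\label{e.sys}
d\Phi\wedge\big(dY+i\gamma(\sigma)\,dX\big)=0.
\end{equation}

If $\Phi=\pm\zeta^2$, where $\zeta=\zeta_1+i\zeta_2$, then \eqref{e.sys} is the
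linear system
\begin{equation}\label{e.CR}
\partial_1Y=\gamma\,\partial_2X,\qquad\partial_2Y=-\gamma\,\partial_1X,\qquad
\gamma=\gamma(\pm2\zeta_1\zeta_2).
\end{equation}

\begin{lemma}\label{l.special}
Fix one of the two signs in \eqref{e.CR}.
\begin{enumerate}
\item[(i)] In some $B_r^+$, \eqref{e.CR} has a Lipschitz solution $(X_0,Y_0)$
which is $C^1$ in each closed quarter disc and satisfies $X_0(\zeta_1,0)=0$,
$Y_0(0)=0$, and $DX_0(0)=e_2$ from both sides.
\item[(ii)] Every positive weak solution of
$\operatorname{div}(\gamma DX)=0$ in a half disc centered at $0$ satisfies
$X(0,\rho)\geq c\rho$ for some $c>0$ and all small $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\gamma_r(\zeta)=\gamma(\pm2r^2\zeta_1|\zeta_2|)$, defined a.e.\ in
$B_1$. As $r\to0$, it converges in the Lipschitz norm on each side of
$\{\zeta_1=0\}$ to a function $\gamma_0$ which is constant on each side. Let
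$V_r\in H^1_0(B_1)$ solve
\[
\operatorname{div}(\gamma_rDV_r)=-\partial_2(\gamma_r-\gamma_0).
\]
Then $V_r$ is odd in $\zeta_2$, and
$\operatorname{div}(\gamma_rD(\zeta_2+V_r))=0$. By the energy estimate and the
Schauder estimate across a flat interface (see \cite{LV}), $V_r\to0$ in $C^1$
on each closed half of $B_{1/2}$. Fix a small $r$. Scaling $\zeta_2+V_r$ back
and multiplying by a constant gives $X_0$. Then \eqref{e.CR} defines $Y_0$.

(ii) In a smaller half disc, let $\tilde X$ be a solution whose boundary values
are smooth, nonnegative, not identically zero, at most $X$, and supported in a
compact part of the open semicircle. Then $0<\tilde X\leq X$. By the boundary
Harnack inequality for divergence form equations \cite{CFMS},
$\tilde X\geq cX_0$ near $0$. The conclusion follows from (i).
\end{proof}

\subsection{The $C^{2,1}$ regularity and its optimality}

\begin{proof}[Proof of Theorem \ref{t.plane}(i)]
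Let $0$ be a regular point with inner normal $e_1$. By Lemmas \ref{l.C1} and
\ref{l.C2}, $D^2u=M(s,\theta)$ near $0$, where $s,\theta$ are continuous up to
$\Gamma$ and vanish at $0$. On $\Gamma$ we have $s=0$, and $\nu$ is the inner
normal. Difference quotients of $u$ solve linear uniformly elliptic equations
in two variables. Hence $D^2u\in W^{1,2}_{loc}(\{u>0\})$; see
\cite[Chapter 12]{GT}.

Let $\omega_1=\nu\cdot dx$ and $\omega_2=\tau\cdot dx$. Since $M\,dx=d(Du)$,
\eqref{e.id1} shows that $E_1=E_2=0$ and that \eqref{e.XY} holds for some $X,Y$
vanishing at $0$. The function $Z=Y+iX$ is a $C^1$ coordinate up to $\Gamma$.
It maps $\{u>0\}$ locally onto $\{X>0\}$. Along $\Gamma=\{X=0\}$ we have
$dx=\tau(\theta)\,dY$, so $Y$ is arclength. It suffices to prove that
$\theta|_\Gamma$ is a $C^{1,1}$ function of $Y$ near $0$, analytic for $Y\neq0$.

By \eqref{e.sys}, $\Phi_X=i\gamma\Phi_Y$, that is,
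\[
\Phi_{\bar Z}=\frac{1-\gamma}{1+\gamma}\,\Phi_Z.
\]
Extend this coefficient evenly in $X$, and by zero outside a small disc. The
Beltrami equation has a quasiconformal solution that fixes $0$, commutes with
complex conjugation and preserves the upper half plane. By the Stoilow
factorization, $\Phi$ is a holomorphic function of it \cite[Chapter 5]{AIM}.
This holomorphic function is real on the real axis, so it extends by
reflection. If $\Phi\equiv0$, then $\Gamma$ is a segment. Otherwise,
\[
\Phi=\pm\chi^m\qquad\mbox{near }0,
\]
where $m\geq1$ and $\chi$ is a quasiconformal homeomorphism near $0$ with the
same three properties.

Consider a half disc centered on $\{X=0\}$ in which $\sigma$ has constant sign.
There $\gamma$ is an analytic function of $\sigma$, and $\sigma$ is a bounded
$W^{1,2}$ solution of
\begin{equation}\label{e.sigma}
(\gamma\sigma_Y)_Y+(\gamma^{-1}\sigma_X)_X=0,\qquad\sigma=0\ \mbox{ on }\{X=0\}.
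\end{equation}
So $\sigma$ is smooth, and in fact analytic, up to the boundary \cite{GT,Mo}.
The same holds for $\theta$, because $\theta_Y=\sigma_X/\gamma$ and
$\theta_X=-\gamma\sigma_Y$. This applies at all small real $Z_0\neq0$. It also
applies at $0$ if $m=1$, which settles that case.

Let $m\geq2$. We claim that
\begin{equation}\label{e.quad}
|\Phi(Z)|\leq C|Z|^2.
\end{equation}
The sector $0<\arg\chi<2\pi/m$ lies in the upper half plane. On it, let
$\zeta=\chi^{m/2}$. Then $\zeta$ ranges over a half disc and $\Phi=\pm\zeta^2$.
As functions of $\zeta$, $X$ and $Y$ are $W^{1,2}_{loc}$ solutions of
\eqref{e.CR}, and $X>0$. By Lemma \ref{l.special}(ii), on the ray
$\arg\chi=\pi/m$,
\[
|Z|\geq X\geq c|\zeta|=c|\Phi|^{1/2}.
\]
Quasiconformal maps are locally quasisymmetric \cite[Chapter 3]{AIM}. Hence the
values of $|Z|$ on each small circle $\{|\chi|=\rho\}$ are comparable, and
\eqref{e.quad} follows.

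Quasisymmetry also gives $c>0$ such that, for small real $Z_0\neq0$ and
$r=c|Z_0|$,
\[
|\chi(Z)-\chi(Z_0)|<\sin(\pi/m)\,|\chi(Z_0)|\qquad\mbox{for }|Z-Z_0|<r.
\]
So $\sigma$ has constant sign in the upper half of this disc. By
\eqref{e.quad}, the functions $r^{-2}\sigma(Z_0+r\,\cdot)$ are uniformly
bounded in $B_1^+$. The De Giorgi and Schauder estimates for \eqref{e.sigma}
bound them uniformly in $C^2(\bar B^+_{1/2})$. Thus
$|\sigma_X(Z_0)|\leq C|Z_0|$ and $|\sigma_{XY}(Z_0)|\leq C$. On $\Gamma$, this
means that $|\theta_Y|\leq C|Y|$ and $|\theta_{YY}|\leq C$ for $Y\neq0$. Hence
$\theta|_\Gamma\in C^{1,1}$.
\end{proof}

The counterexample is obtained by reversing this construction with $m=2$.

\begin{proof}[Proof of Theorem \ref{t.plane}(ii)]
In a small half disc, let $\Phi=\zeta^2$, which defines $s$ and $\theta$. Let
$(X,Y)=(X_0,Y_0)$ be given by Lemma \ref{l.special}(i), and define
$\omega_1,\omega_2$ by \eqref{e.XY}. Then $E_1=E_2=0$. By \eqref{e.id2}, there
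is a Lipschitz map $x(\zeta)$ with $x(0)=0$ and
$dx=\nu\omega_1+\tau\omega_2$.

Consider the piecewise linear homeomorphism equal to $(\zeta_2,\zeta_1)$ for
$\zeta_1\geq0$ and to $(\zeta_2,\sqrt{k_0}\,\zeta_1)$ for $\zeta_1<0$. Its
difference from $x$ has a Lipschitz constant on $B_r^+$ that tends to $0$ as
$r\to0$. So $x$ is bi-Lipschitz on a small closed half disc. It maps the
diameter onto a curve $\Gamma$, and the half disc onto a one-sided neighborhood
$\Omega$ of $0\in\Gamma$ into which $e_1$ points. Along $\Gamma$ we have
$dx=\tau(\theta)\,dY$. Thus $\Gamma$ is a $C^1$ curve with arclength $Y$.

By \eqref{e.id1}, $M(s,\theta)\,dx$ is closed. Since $M$ is symmetric and is
Lipschitz as a function of $x$, there is $u\in C^{2,1}(\bar\Omega)$ with
$D^2u=M$ and $u(0)=|Du(0)|=0$. It solves \eqref{e.eig}. On $\Gamma$ we have
$s=0$, hence $M\tau=0$, and therefore $u=|Du|=0$. As $u_{11}>0$, $u$ is positive
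in $\Omega$ near $0$. Extending $u$ by zero, dividing by $\Lambda$ or $\lambda$,
and rescaling, we obtain a solution of \eqref{e.obs} for which $0$ is regular.

Finally, $\theta=\zeta_1^2$ on the diameter, and \eqref{e.CR} gives
\[
\lim_{Y\to0^+}\frac{\theta}{Y^2}=1,\qquad
\lim_{Y\to0^-}\frac{\theta}{Y^2}=\frac1{k_0}.
\]
Since $k_0\neq1$, the tangent angle is not a $C^2$ function of arclength. Hence
$\Gamma$ is not $C^3$.
\end{proof}

\section{Free boundaries with unbounded curvature}\label{S5}

We construct a solution whose contact set is locally strictly convex and has
normal $\nu$ at the origin. If its curvature were finite there, a third order
blow-up would produce a cubic solution. This is impossible when the vectors
$A\nu$, $A\in\A_\nu$, are not all equal.

\begin{proof}[Proof of Theorem \ref{t.corner}]
\emph{Step 1: reduction.} Let $\xi=\nu/\sqrt{h(\nu)}$. By \eqref{e.conormal},
there are $A^\pm\in\A_\nu$ and $e\in\R^n$ with $A^+\xi\cdot e\neq A^-\xi\cdot e$.
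The vectors $e$ and $\xi$ are independent, because $A^\pm\xi\cdot\xi=1$. By
considering functions of $(e\cdot x,\xi\cdot x)$, we may assume that
\[
n=2,\qquad\nu=e_2,\qquad h(e_2)=a^\pm_{22}=1,\qquad a^+_{12}\neq a^-_{12}.
\]
We look for the Legendre transform of $u$ in the form $v=y_2^2/2-w$. By
\eqref{e.T}, the equation $F(D^2u)=1$ becomes $\max_{A\in\A}G_A(D^2w)=0$, where
\[
G_A(M)=a_{11}M_{11}+\frac{a_{11}M_{12}^2+2a_{12}M_{12}+a_{22}}{1-M_{22}}-1.
\]
Each $G_A$ is convex in $\{M_{22}<1\}$, and its derivative at $0$ is $A$. Fix a
small $\rho>0$. Let $G$ be the supremum of the tangent affine functions of all
the $G_A$ at all points of $\{\|M\|\leq\rho\}$. Then $G$ is convex and
uniformly elliptic, $G=\max_AG_A$ for $\|M\|\leq\rho$, and $G(0)=0$. Moreover,
$G(\varepsilon M)/\varepsilon\to F_{e_2}(M)$ locally uniformly as
$\varepsilon\to0^+$. In the rest of the proof, a supersolution is a viscosity
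solution of $\M^-(D^2q)\leq0$ with the ellipticity constants of $G$.

\emph{Step 2: construction.} Let $\psi(y_1)=\sqrt{1+y_1^2}$. By Perron's method
with the barriers $y_2\psi\pm Cy_2(1-y_2)$, there is a solution of
\[
G(D^2w)=0\ \mbox{ in }\R\times(0,1),\qquad|w-y_2\psi(y_1)|\leq Cy_2(1-y_2).
\]
It is locally $C^{2,\alpha}$ up to the boundary, by the interior and boundary
estimates for convex equations \cite{CC,Kr,SS}.

Since $G$ is convex, the second differences $w(y+se_1)+w(y-se_1)-2w(y)$ are
supersolutions. They are bounded, and nonnegative on the boundary of the strip.
Hence they are nonnegative. Thus $w_{11}$ is a nonnegative supersolution, equal
to $\psi''>0$ on $\{y_2=1\}$. By the strong maximum principle and the Hopf
lemma, $w_{11}/y_2$ has a positive lower bound on bounded sets.

The function $p(y_1)=w_2(y_1,0)$ is $C^1$ and convex, and $|p-\psi|\leq C$. So
it attains a minimum. After translating in $y_1$ and subtracting a multiple of
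$y_2$ from $w$, we have $p\geq0$ and $p(0)=p'(0)=0$. Then $w(0)=|Dw(0)|=0$ and
$w_{11}(0)=w_{12}(0)=0$. The equation gives $D^2w(0)=0$.

Near $0$, we therefore have $\|D^2w\|\leq\rho$ and can invert the Legendre
transform: $x=(y_1,v_2)$ and $u=y_2v_2-v$. The function $u$ solves $F(D^2u)=1$
in $\{x_2>-p(x_1)\}$ and is $C^2$ up to the boundary, where $u=|Du|=0$. It is
positive because $u_2=y_2>0$, and $D^2u(0)=e_2\otimes e_2$. Extended by zero
and rescaled, it solves \eqref{e.obs}, and $0$ is a regular point. It remains
to show that $p(y_1)/y_1^2$ is unbounded as $y_1\to0$.

\emph{Step 3: blow-up.} Suppose instead that $p\leq C_0y_1^2$ near $0$. For
$0<r\leq1$, let
\[
m(r)=\inf_{B_r^+}\frac{w_{11}}{y_2},\qquad
\Theta(r)=\max_{r\leq s\leq1}\frac{\|D^2w\|_{L^\infty(B_s^+)}}{s}.
\]
Both functions are nonincreasing and at least $m(1)>0$. For $|y_1|<r$, we have
$p(y_1)+p(-y_1)\geq m(r)y_1^2$. So $m\leq2C_0$, and $m(r)$ has a finite limit as
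$r\to0$.

There are $r_j\to0$ and $c>0$ such that, with $\Theta_j=\Theta(r_j)$,
\[
\|D^2w\|_{L^\infty(B_{r_j}^+)}\geq c\,r_j\Theta_j.
\]
If $\Theta$ is bounded, any sequence will do. Otherwise, take for $r_j$ a point
where the maximum defining $\Theta(1/j)$ is attained. In particular,
$\varepsilon_j:=r_j\Theta_j\to0$. Let $W_j(y)=w(r_jy)/(r_j^3\Theta_j)$. Then
$G(\varepsilon_jD^2W_j)=0$, $W_j$ vanishes on $\{y_2=0\}$, and $DW_j$ and
$D^2W_j$ vanish at $0$. Moreover,
\[
\|D^2W_j\|_{L^\infty(B_1^+)}\geq c,\qquad
\|D^2W_j\|_{L^\infty(B_R^+)}\leq R\quad\mbox{for }1\leq R\leq1/r_j.
\]
By the $C^{2,\alpha}$ estimates, a subsequence converges in $C^2_{loc}$ of the
closed half plane to a function $W$ with
\begin{equation}\label{e.W}
F_{e_2}(D^2W)=0,\qquad D^2W(0)=0,\qquad D^2W\not\equiv0.
\end{equation}

Let $\kappa=\lim m(r_j)/\Theta_j\in[0,\infty)$. We claim that
$W_{11}=\kappa y_2$. The function $W_{11}-\kappa y_2$ is a nonnegative
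supersolution in the half plane. If it is not identically zero, it is positive.
In that case, the functions
\[
q_j=(W_j)_{11}-\frac{m(4r_j)}{\Theta_j}\,y_2
\]
are nonnegative supersolutions in $B_4^+$, uniformly positive on compact
subsets for large $j$. The Hopf barrier gives $q_j\geq c_1y_2$ in $B_1^+$, with
$c_1>0$ independent of $j$. Hence
\[
m(r_j)\geq m(4r_j)+c_1\Theta_j\geq m(4r_j)+c_1m(1).
\]
This contradicts the convergence of $m$, and the claim follows.

Thus $W=\frac\kappa2y_1^2y_2+y_1a(y_2)+b(y_2)$ with $a,b\in C^2$. Divide the
equation in \eqref{e.W} by $|y_1|$ and let $y_1\to\pm\infty$. We obtain
\[
F_{e_2}(N)=F_{e_2}(-N)=0,\qquad
N=\begin{pmatrix}0&\kappa\\ \kappa&a''(y_2)\end{pmatrix}.
\]
So $\tr(AN)=0$ for all $A\in\A_{e_2}$, and in particular
$2a_{12}^\pm\kappa+a''=0$. Since $a^+_{12}\neq a^-_{12}$, we get $\kappa=0$ and
$a''\equiv0$. Then $a'\equiv W_{12}(0)=0$, and the equation gives $b''\equiv0$.
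Hence $D^2W\equiv0$, which contradicts \eqref{e.W}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.iff}]
If (a) holds, every direction is admissible for some $K$ and $\beta$, by Remark
\ref{r.semi}. Lemma \ref{l.C1} and Theorem \ref{t.main}(i) then give (b).
Clearly (b) implies (c), and (c) implies (a) by Theorem \ref{t.corner}.
\end{proof}

\end{document}
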